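\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{rema}{Remark}
\newtheorem{defn}{Definition}
\newcommand{\dd}{\,\mathrm{d}}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}

\title{The number of components of a random real hypersurface has variance of the same order as its mean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the number of connected components of the zero set of a Gaussian homogeneous polynomial of degree $n$ on the sphere $S^d$. Nazarov and Sodin found the asymptotics of its mean, and showed for $d=2$ that its variance grows at least like some positive power of $n$. The percolation heuristic of Bogomolny and Schmit suggests that the variance and the mean have the same order. We prove this in every dimension $d\ge2$ for the Kostlan ensemble and for the band-limited ensembles, among them the real Fubini--Study ensemble. For spherical harmonics we do not reach the predicted order $n^d$, but we place the variance between constant multiples of $n^{d-1}$ and $n^{d+1}$. The proof involves a fibration by translations resembling one which Crane and Volkov used to study a model of consensus formation.
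\end{abstract}

\section{Introduction}
\subsection{Three ensembles of random polynomials}

Fix $d\ge2$. Let $V$ be a space of real homogeneous polynomials of degree $n$, restricted to $S^d$, with an $O(d+1)$-invariant inner product. Let $f$ be a standard Gaussian vector in $V$, the inner product being normalized so that $\E f(x)^2=1$. Write $\mathcal H_\ell$ for the space of spherical harmonics of degree $\ell$. We consider three classical choices, each with a natural inverse wavelength $L$.
\begin{itemize}
\item[(K)] The \emph{Kostlan ensemble}: $\E f(x)f(y)=(x\cdot y)^n$, and $L=\sqrt n$.
\item[(B)] The \emph{band-limited ensemble} with a fixed parameter $\alpha\in[0,1)$: $V$ is the sum of the $\mathcal H_\ell$ with $\alpha n\le\ell\le n$ and $\ell\equiv n \pmod 2$, the inner product is a multiple of that of $L^2(S^d)$, and $L=n$. The case $\alpha=0$ is the \emph{real Fubini--Study ensemble}.
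\item[(H)] \emph{Random spherical harmonics}: $V=\mathcal H_n$, and $L=n$.
\end{itemize}
Let $N=N(f)$ be the number of connected components of $\{f=0\}\subset S^d$. Almost surely this set is a smooth hypersurface, and then $f$ has $N+1$ nodal domains.

Nazarov and Sodin \cite{NS09,NS16} showed that $\E N/L^d$ tends to a positive limit. Much less is known about the fluctuations. By comparing nodal domains in two dimensions with critical percolation clusters, Bogomolny and Schmit \cite{BS} predicted that the variance is proportional to the mean. In \cite{NS20} it was proved that $\Var N$ grows at least like an unspecified positive power of $L$, for regular invariant ensembles on $S^2$. That argument depends on planarity. The difficulty is that $N$ is not a local statistic: when two pieces of the zero set touch, the effect on $N$ can depend on $f$ arbitrarily far away.

{\bf Our aim is to find the order of $\Var N$ for (K) and (B) in all dimensions, and to bring both bounds for (H) within a factor $n$ of the predicted order.}

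\subsection{Rescaled models}\label{SS: rescaled}

From now on $f$ is regarded as a function on the sphere $M$ of radius $L$, whose volume $|M|$ is a constant multiple of $L^d$. We fix a point $o\in M$. Let $K(x,y)=\E f(x)f(y)$ and $K_x=K(x,\cdot)$. Then $K_x$ is a unit vector of $V$, and $\langle h,K_x\rangle=h(x)$ for $h\in V$.

A \emph{frame} $e$ is a linear isometry from $\R^d$ to the tangent space at a point $y(e)\in M$. The measure $\dd e$ on frames is the volume measure of $M$ combined with the Haar probability measure of $O(d)$. Put
$$f_e(u)=f(\exp_{y(e)}(eu))\,,\qquad u\in\R^d\,.$$
As $n\to\infty$, $f_e$ converges in law to a stationary Gaussian field $F$. The spectral measure $\mu$ of $F$ is standard Gaussian for (K), uniform on $\{\alpha\le|\xi|\le1\}$ for (B), and uniform on the unit sphere for (H). In each case its support contains the unit sphere. With $\sigma^2=\E(\partial_1f_e(0))^2$, which has a positive limit, the vector
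$$X_e=\bigl(f_e(0),\,\sigma^{-1}\nabla f_e(0)\bigr)$$
is standard Gaussian in $\R^{d+1}$.

A \emph{singular zero} of a function is a point where it vanishes together with its gradient. It is \emph{non-degenerate} if the Hessian there is invertible. Let $V_x\subset V$ consist of the functions with a singular zero at $x$. We write $\P^x$ and $\E^x$ for the standard Gaussian law on $V_x$, which is the law of $f$ given $f(x)=0$, $\nabla f(x)=0$. Similarly $F^\circ$ denotes $F$ conditioned to have a singular zero at the origin.

Since $f(-x)=(-1)^nf(x)$, the relevant distance is $\rho(x,y)=\operatorname{dist}(x,\{y,-y\})$. Define $\kappa(x,y)=(1+\rho(x,y))^{-\beta}$, where
$$\beta=\tfrac{d+1}2,\ S=1\quad\text{for (K) and (B)}\,,\qquad \beta=\tfrac{d-1}2,\ S=n\quad\text{for (H)}\,.$$
In all three cases
\begin{equation}\label{E: S}
\int_M\kappa(x,y)^2\dd y\le CS\,.
\end{equation}
Throughout, $n$ is sufficiently large. The positive constants $c,C$ depend only on $d$, $\alpha$ and objects that have been fixed once and for all.

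\subsection{Outline and results}

Our main result settles the order of the variance for the first two ensembles.

\begin{thm}\label{T: main}
Let $d\ge2$. For the ensembles (K) and (B), and all sufficiently large $n$,
$$cL^d\le\Var N\le CL^d\,.$$
Thus $\Var N$ has order $n^{d/2}$ for (K) and order $n^d$ for (B).
\end{thm}

For spherical harmonics we fall short of the prediction, and prove the following.

\begin{thm}\label{T: harmonics}
Let $d\ge2$. For the ensemble (H), and all sufficiently large $n$,
$$cn^{d-1}\le\Var N\le Cn^{d+1}\,.$$
In particular, the number of nodal domains of a random spherical harmonic of degree $n$ on $S^2$ has variance at least $cn$.
\end{thm}

The two theorems together say that
\begin{equation}\label{E: both}
c\,|M|/S\;\le\;\Var N\;\le\;C\,|M|\,S\,,
\end{equation}
and we prove them in this form.

One step of the method resembles an argument of Crane and Volkov \cite{CV}, who showed that the limit point of the Jante's law process is absolutely continuous. They cut the space of inputs into semi-algebraic cells, and fibre each cell by a common translation of the inputs. On a fibre the conditional law is explicit and the outcome moves in a known way, so the outcome is spread out. Here the cells are the chambers of $V$ on which the zero set is smooth. The translation is $f\mapsto f+tK_y$, which raises all values of $f$ near $y$ by nearly the same amount. Along a fibre $N$ moves by jumps at the walls of the chambers. After the preliminaries in \S\ref{S: prelim}, we average these jumps over the fibres in \S\ref{S: fibres}.

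In \S\ref{S: pinch} we exhibit a wall at which the jump is known, whatever $f$ does far away. As in \cite{CV}, we construct one deterministic configuration for the limiting model and show that it survives perturbation.

One fibration gives only a bounded amount of variance, so in \S\ref{S: lower} we use all base points $y$ together. The main difficulty is that a translation aimed at $y$ also pushes $f$ through distant walls, where the signs of the jumps are unknown. We translate at $y$ only when $f$ is within $\delta$ of having a singular zero there. The combined push at a distant point then has size $\sqrt{\delta S}$, which is harmless when $\delta$ is a small multiple of $1/S$. No percolation estimate is needed.

The upper bound is proved in \S\ref{S: upper}. Two technical proofs are left to Appendices 1 and 2, and Appendix 3 describes what stops us in case (H).

\subsection{Related models}

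To our knowledge, the best earlier lower bound for these ensembles is that of \cite{NS20}, and none tending to infinity was known for $d\ge3$. For (H) on $S^2$, the concentration inequality of \cite{NS09} gives an upper bound with an exponent slightly below $4$.

More is known for a fixed stationary field observed in a growing Euclidean domain, through the work of Beliaev, McAuley and Muirhead. In \cite{BMM22} they obtained lower bounds at levels where the mean density of components has non-zero derivative; for level sets this excludes the level zero, by symmetry. In \cite{BMM24} they proved a central limit theorem, with variance of volume order, for rapidly decorrelating fields such as the Bargmann--Fock field, which is the local limit of (K). In \cite{BMM25} they derived a covariance formula, which gives upper bounds in terms of the integral of $|K|$. These results do not concern polynomial ensembles, and the limiting kernels of (B) and (H) are not integrable.

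Several of our tools have precedents. Fibring a measure in order to study the law of a functional is Davydov's stratification method \cite{DLS}. Proposition~\ref{P: fibres} is a finite-dimensional relative of the pivotal formulas of Beliaev, Muirhead and Rivera \cite{BMR} and of \cite{BMM25}, and \S\ref{S: upper} starts from the same Gaussian interpolation as those papers. Enclosing components by a barrier is an idea from \cite{NS09}. The last step of \S\ref{S: lower} is the Cram\'er--Rao argument, and Lemma~\ref{L: Gaussian} is a variant of Arcones' inequality \cite{Arc} with $L^1$ norms.

\section{Preliminaries}\label{S: prelim}

The following properties of the kernels are standard; see Appendix 1.

\begin{lemma}\label{L: kernel}
\begin{itemize}
\item[(a)] For all $i,j\ge0$ we have $|\nabla_x^i\nabla_y^jK(x,y)|\le C_{ij}\,\kappa(x,y)$.
\item[(b)] For every $m$, $f_e\to F$ in law in $C^m$ on compact sets, and the covariances converge with all their derivatives.
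\item[(c)] $|K(x,y)|<1$ unless $y=\pm x$.
\item[(d)] $\sum_{j\le d}\int_M|\nabla^jh|^2\le CS\|h\|^2$ for all $h\in V$.
\end{itemize}
\end{lemma}

By (a), unit vectors of $V$ are bounded in every $C^m$ norm. By (a), Sobolev embedding and Gaussian concentration, the $C^m$ norm $\Lambda$ of $f$ on a ball of fixed radius has Gaussian tails, uniformly in $n$. If $Y$ is a vector of linear functionals of $f$ whose covariance matrix is at least $\frac34I$, then
\begin{equation}\label{E: conditional moments}
\E(\Lambda^p\mid Y=a)\le C_p(1+|a|)^p\,,\qquad p\ge1\,.
\end{equation}
Indeed, the conditioned function is the sum of an element of $V$ of norm at most $2|a|$ and an orthogonal projection of $f$, and Jensen's inequality applies to the latter.

\begin{lemma}\label{L: limit}
\begin{itemize}
\item[(a)] Let $G(u)=\int\cos(\xi\cdot u)\,\nu(\mathrm d\xi)$, where $\nu$ is a finite signed measure on the unit sphere, and suppose $G(0)=0$. Then $G$ lies in the support of $F^\circ$ in $C^2$ of any bounded domain.
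\item[(b)] Almost surely the origin is the only singular zero of $F^\circ$.
\item[(c)] For unit vectors $v,v'$, the variable $\partial_v\partial_{v'}F(0)$ is not in the span of $F(0)$ and $\nabla F(0)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The support of $F$ is the closure of its Cameron--Martin space. That space contains the $\mu$-average of $\cos(\xi\cdot u)$ over any small ball centred on the unit sphere, so its closure contains $G$. The field $F^\circ$ is the image of $F$ under a continuous linear projection which fixes $G$.

(b) Let $u\ne0$. A linear relation among the values of $F$ and $\nabla F$ at $0$ and $u$ gives affine functions $p_1,p_2$ with $p_1(\xi)+p_2(\xi)e^{i\xi\cdot u}=0$ on the unit sphere. Parametrize a great circle through $u/|u|$ by $z=e^{i\theta}$. Then $p_1,p_2$ are rational in $z$, while $\exp(i|u|(z+z^{-1})/2)$ is not. So $p_1,p_2$ vanish on all such circles, and hence identically. Therefore $(F^\circ(u),\nabla F^\circ(u))$ has a density on $\R^{d+1}$, bounded locally uniformly in $u\ne0$. By Bulinskaya's lemma \cite[Proposition 6.11]{AW}, a $C^1$ field from an open subset of $\R^d$ to $\R^{d+1}$ with this property a.s.\ omits the value $0$.

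(c) Otherwise $(\xi\cdot v)(\xi\cdot v')$ would be constant on the unit sphere. It vanishes for $\xi\perp v$, but not identically.
\end{proof}

Next we record what we need from Morse theory.

\begin{lemma}\label{L: Morse}
Let $\Omega$ be either $M$ or a compact domain in $\R^d$. Let $G$ be smooth on $\Omega$ and non-zero on $\partial\Omega$, and suppose its singular zeros $x_1,\dots,x_r$ are non-degenerate. Every $G'$ in some $C^2$ neighbourhood of $G$ has a unique critical point near each $x_i$, with critical value $c_i(G')$ say, and has no singular zero other than possibly these points. If no $c_i(G')$ vanishes, the number of components of $\{G'=0\}$ depends only on their signs. Changing one sign changes this number by at most one.
\end{lemma}
\begin{proof}
The first claim follows from the implicit function theorem and compactness. Take bump functions $\beta_i$ with disjoint supports, equal to $1$ near $x_i$, and put $G_t=G+t(G'-G)$. The functions
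$$G_t+\sum_i\bigl(c_i(G')-c_i(G_t)\bigr)\beta_i\,,\qquad0\le t\le1\,,$$
stay close to $G$ and have no singular zeros, so their zero sets are isotopic. We may therefore replace $G'$ by $G+\sum_i c_i(G')\beta_i$. By the Morse lemma, the zero set near $x_i$ is then a level set of a non-degenerate quadratic form. Changing the sign of $c_i$ performs a single surgery. This can create or remove one component, join two components, split one into two, or leave their number unchanged.
\end{proof}

Call an integrable function $\phi$ on $\R^r$ \emph{balanced} if its integral against the standard Gaussian density times any polynomial of degree at most one is zero. We write $\|\phi\|_1$ for the $L^1$ norm with respect to Lebesgue measure. The next lemma is proved in Appendix 2.

\begin{lemma}\label{L: Gaussian}
Let $X\in\R^{d+1}$ and $Y,Y'\in\R^r$ be jointly Gaussian, each being standard. Suppose that the cross-covariance matrices of $(X,Y)$, $(X,Y')$ and $(Y,Y')$ have operator norms $\kappa_1,\kappa_2,\kappa_3\le\frac14$. If $\phi$ is balanced then
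$$\bigl|\E(\phi(Y)\phi(Y')\mid X=0)\bigr|\le C_{d,r}\|\phi\|_1^2\,\bigl(\kappa_3^2+\kappa_1\kappa_2\kappa_3+\kappa_1^2\kappa_2^2\bigr)\,.$$
Taking $X$ independent of $(Y,Y')$ gives $|\E\,\phi(Y)\phi(Y')|\le C_{d,r}\|\phi\|_1^2\kappa_3^2$.
\end{lemma}

\section{Reduction to a single wall}\label{S: fibres}

For fixed $n$, the function $N$ is bounded on $V$ (see \cite{Mil}), and it is locally constant on the set of $f$ without singular zeros.

\begin{defn}
The pair $(f,x)$ is \emph{simple} if $x$ is a non-degenerate singular zero of $f$, and $\pm x$ are the only singular zeros of $f$. By Lemma~\ref{L: Morse}, near such an $f$ the function $N$ takes a value $N_+$ where the critical value near $x$ is positive, and a value $N_-$ where it is negative. Put $\eps(f,x)=N_+-N_-$. For other pairs put $\eps(f,x)=0$.
\end{defn}

The jump $\eps$ is invariant under $O(d+1)$, and
\begin{equation}\label{E: eps}
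|\eps|\le2\,,\qquad\eps(-f,x)=-\eps(f,x)\,,\qquad\eps(f,-x)=(-1)^n\eps(f,x)\,.
\end{equation}

\begin{prop}\label{P: fibres}
For every $h\in V$ and every Schwartz function $\varphi$ on $V$,
\begin{equation}\label{E: fibres}
-\int_VN\,\partial_h\varphi\dd f=\frac1{2\sigma^d}\int_Mh(x)\int_{V_x}\eps(f,x)\,|\det\nabla^2f(x)|\,\varphi(f)\dd f\dd x\,.
\end{equation}
Moreover, $(f,x)$ is simple for $\P^x$-a.e.\ $f$ whose Hessian at $x$ is invertible.
\end{prop}
\begin{proof}
We may assume that $\|h\|=1$ and, by a cut-off, that $\varphi$ has compact support. The set $\mathcal I=\{(f,x):f\in V_x\}$ is a vector bundle over $M$, of total dimension $\dim V-1$. Let $\pi:\mathcal I\to h^\perp$ send $(f,x)$ to the orthogonal projection of $f$. Thus $\pi^{-1}(g)$ lists the singular zeros met along the fibre $\{g+th:t\in\R\}$.

A tangent vector $(\dot f,\dot x)$ to $\mathcal I$ satisfies $\dot f(x)=0$ and $\nabla\dot f(x)=-\nabla^2f(x)\dot x$. The functionals $f(x)$ and $\sigma^{-1}\nabla f(x)$ are orthonormal coordinates on $V_x^\perp$. So, with respect to $\dd f\dd x$, the differential of $(f,x)\mapsto f$ maps into $K_x^\perp$ with Jacobian $\sigma^{-d}|\det\nabla^2f(x)|$. Projection from $K_x^\perp$ to $h^\perp$ multiplies volumes by $|h(x)|$. The area formula gives
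\begin{equation}\label{E: area}
\int_{h^\perp}\sum_{\pi^{-1}(g)}\Phi\dd g=\sigma^{-d}\int_M\int_{V_x}\Phi(f,x)\,|h(x)|\,|\det\nabla^2f(x)|\dd f\dd x
\end{equation}
for non-negative or integrable $\Phi$.

We claim that for a.e.\ $g$ all pairs in $\pi^{-1}(g)$ are simple and have $h(x)\neq0$. By Sard's theorem a.e.\ $g$ is a regular value, so its pairs are isolated and non-degenerate, with $h(x)\ne0$. The regular points of $\pi$ are covered by countably many smooth branches $g\mapsto(g+t_i(g)h,\,x_i(g))$. Differentiating $(g+t_ih)(x_i)=0$ gives
$$\mathrm dt_i(\dot g)=-\dot g(x_i)/h(x_i)\,.$$
At almost every point of $\{t_i=t_j\}$ we have $\mathrm dt_i=\mathrm dt_j$. There the vectors $K_{x_i}/h(x_i)$ and $K_{x_j}/h(x_j)$ have the same inner products with $h^\perp$. They also have the same inner product with $h$, so they are equal. By Lemma~\ref{L: kernel}(c), $x_j=\pm x_i$, which proves the claim.

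On such a fibre, $t\mapsto N(g+th)$ is a step function with locally finitely many jumps. The jump at a wall is $\eps(f,x)\operatorname{sgn}h(x)$, and by \eqref{E: eps} this expression is the same at $x$ and $-x$. Integration by parts along the fibre yields
$$-\int_\R(N\,\partial_h\varphi)(g+th)\dd t=\frac12\sum_{\pi^{-1}(g)}\eps(f,x)\operatorname{sgn}h(x)\,\varphi(f)\,.$$
Now integrate over $g$ and use \eqref{E: area}. For the last assertion, take $\Phi$ in \eqref{E: area} to be the indicator of the non-simple pairs. This proves it for a set of $x$ of positive measure, and hence for all $x$ by invariance.
\end{proof}

\section{A component can be pinched off, with positive probability}\label{S: pinch}

The zero set of the following function contains two beads which touch at one point.

\begin{lemma}\label{L: beads}
There are a compact domain $\Omega\subset\R^d$ with $0$ in its interior, and a function $G$ as in Lemma~\ref{L: limit}(a), with these properties. The function $G$ is positive on $\partial\Omega$. Its only singular zero in $\Omega$ is the origin, which is non-degenerate. For small $s>0$, the zero set of $G+s$ in $\Omega$ has exactly one more component than that of $G-s$.
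\end{lemma}
\begin{proof}
Write $u=(u_1,u')$ and $r=|u'|$. Let $J(r)$ be the average of $\cos(r\omega_1)$ over unit vectors $\omega\in\R^{d-1}$. This is a normalized Bessel function, equal to $\cos r$ when $d=2$. If $j$ is its first positive zero, we can choose $r_0>j$ with $J'<0$ on $(0,r_0]$. Put $\lambda=j/r_0$ and $a=\sqrt{1-\lambda^2}$. For $0\le t\le1$ the function
$$U_t(u)=\cos(tu_1)\,J(\sqrt{1-t^2}\,r)$$
is an average of waves $\cos(\xi\cdot u)$ with $|\xi|=1$. Let $\Omega=\{|u_1|\le2\pi/a,\ r\le r_0\}$, and consider
$$G_0=U_0-U_a=J(r)-\cos(au_1)J(\lambda r)\,.$$

On $r=r_0$ we have $G_0=J(r_0)<0$. On the three discs $u_1\in\{0,\pm2\pi/a\}$ we have $G_0=J(r)-J(\lambda r)\le-cr^2$. The centres of these discs are singular zeros, with Hessian equal to $a^2$ in the direction $u_1$ and $-a^2/(d-1)$ in the other directions. There are no further singular zeros. Indeed, for $r<r_0$ the derivative $\partial_1G_0$ vanishes only on these discs and on $u_1=\pm\pi/a$. There $G_0=J(r)+J(\lambda r)$, which equals $2$ at $r=0$ and has negative radial derivative elsewhere.

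Now let $G_1=G_0+\theta(U_{a/2}-U_0)$, with $\theta>0$ small. The added term has zero gradient at the three centres. It vanishes at the origin and equals $-2\theta$ at the other two centres. Hence $G_1<0$ on $\partial\Omega$, and the origin is the only singular zero of $G_1$ in $\Omega$. It is still non-degenerate, with the same signature, and $G_1\le0$ on the middle disc.

Near the origin, the zero set of $G_1-s$ is a two-sheeted hyperboloid. Its sheets belong to different components, since $G_1-s$ is negative on the middle disc and on $\partial\Omega$. In passing to $G_1+s$ these two components are joined, so the count drops by one. Take $G=-G_1$.
\end{proof}

Let $\A$ be an open $C^2(\Omega)$ neighbourhood of $G$ as in Lemma~\ref{L: Morse}, small enough that its members are positive on $\partial\Omega$ and have invertible Hessian at the origin. By Lemma~\ref{L: limit}(a),
$$p_0:=\P(F^\circ\in\A)>0\,.$$
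In particular the polynomial $\det\nabla^2F^\circ(0)$ in Gaussian variables is not identically zero, so it is a.s.\ non-zero.

Let $e$ be a frame at $o$, and suppose that $(f,o)$ is simple and $f_e\in\A$. The zero set of $f$ does not meet the boundaries of the two antipodal copies of $\Omega$ in $M$. Each copy contributes $1$ to the jump, and the rest of $M$ contributes nothing. Hence $\eps(f,o)=2$. With \eqref{E: eps} and Proposition~\ref{P: fibres}, this gives
\begin{equation}\label{E: sign}
\eps(f,o)\ge2\bigl(2\cdot\mathbf 1_\A(f_e)-1\bigr)\qquad\P^o\text{-a.s.}
\end{equation}

We want to detect $\A$ using finitely many derivatives. List the partial derivatives of $F$ at $0$ by increasing order, discard each one that is a linear combination of earlier ones, and apply the Gram--Schmidt procedure. After the first $d+1$ terms, which are $F(0)$ and the normalized gradient, we obtain independent standard Gaussians $Z_1,Z_2,\dots$. These determine $F^\circ$, because the Taylor series of $e^{i\xi\cdot u}$ converges in $L^2(\mu)$.

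Given $k$, and $n$ large, apply Gram--Schmidt to the corresponding first $d+1+k$ derivatives of $f_e$. The result is a standard Gaussian vector
$$Y_e=(X_e,Z_e)\in\R^{d+1}\times\R^k\,,$$
and the coefficients used to form it converge as $n\to\infty$. We always take $k$ large enough to include all retained second derivatives. Then
\begin{equation}\label{E: Hessian}
\nabla^2f_e(0)=H_n(Y_e)
\end{equation}
for linear maps $H_n$ converging to a limit $H_\infty$. For (K) and (B) this holds because $\mu$ has support with non-empty interior, so that nothing is discarded. For (H) just one second derivative is discarded, and it is recovered from $\Delta f=-n^{-2}n(n+d-1)f$.

\begin{prop}\label{P: b}
There exist $k$ and a smooth compactly supported $b:\R^k\to[0,1]$ such that $H_\infty(0,z)$ is invertible for every $z$ in the support of $b$, and, for a frame $e$ at $o$,
$$\liminf_{n\to\infty}\E^o\bigl[\eps(f,o)\,b(Z_e)\bigr]\ge p_0\,.$$
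\end{prop}
\begin{proof}
By martingale convergence, $\mathbf 1_\A(F^\circ)$ is an $L^1$ limit of functions of $Z_1,\dots,Z_k$ with values in $[0,1]$. The set where $H_\infty(0,z)$ is invertible is open and has full measure. So we can choose $k$, and $b$ supported in this set, with $\E|b(Z_1,\dots,Z_k)-\mathbf 1_\A(F^\circ)|\le p_0/2$. Then
$$\E\bigl[b\cdot(2\cdot\mathbf 1_\A(F^\circ)-1)\bigr]\ge p_0/2\,.$$
The integrand is bounded and lower semicontinuous, since $\A$ is open and $b\ge0$. The result follows from Lemma~\ref{L: kernel}(b), the portmanteau theorem and \eqref{E: sign}.
\end{proof}

\section{Proof of the lower bound}\label{S: lower}

Fix $k$ and $b$ as in Proposition~\ref{P: b}. By Lemma~\ref{L: kernel}(a), the cross-covariance matrix of $Y_e$ and $Y_{e'}$ has norm at most $C\kappa(y(e),y(e'))$. Fix $R$ so that this is at most $\frac14$ whenever $\rho(y(e),y(e'))\ge R$. Let $\Lambda_y=1+\|f\|_{C^3(B(y,R+1))}$.

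Fix a smooth even function $\chi$ supported in $(-1,1)$, with $\chi(0)=1$ and $\int\chi=0$. Fix also a smooth probability density $\eta$ supported in the unit ball of $\R^d$. For small $\delta>0$ and $(s,v,z)\in\R\times\R^d\times\R^k$, define
\begin{align*}
w(s,v,z)&=e^{s^2/2}\,\chi(s/\delta)\,\delta^{-d}\eta(v/\delta)\,b(z)\,,\\
q(s,v,z)&=sw-\partial_sw=-e^{s^2/2}\,\delta^{-1}\chi'(s/\delta)\,\delta^{-d}\eta(v/\delta)\,b(z)\,.
\end{align*}
Both $\chi$ and $\chi'$ are orthogonal to $1$ and $s$, so $w$ and $q$ are balanced. Their supports are uniformly bounded, and
\begin{equation}\label{E: norms}
\|w\|_1\le C\delta\,,\qquad\|q\|_1\le C\,.
\end{equation}
Constants will not depend on $\delta$. One should think of $w(Y_e)$ as the speed at which we translate $f$ in the direction $K_{y(e)}$. We shall compare $N$ with the centred random variable
$$T=\int q(Y_e)\dd e\,.$$

Let $\gamma$ be the standard Gaussian density on $V$. Translation by $K_{y(e)}$ changes the first coordinate of $Y_e$ at unit speed and fixes the others. So for $h=K_{y(e)}$ and $\varphi=w(Y_e)\gamma$ we have $-\partial_h\varphi=q(Y_e)\gamma$. Apply Proposition~\ref{P: fibres}, integrate over $e$, and use rotation invariance to move $x$ to $o$. The outcome is
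\begin{equation}\label{E: covariance}
\Cov(N,T)=\frac{|M|}{2(2\pi)^{(d+1)/2}\sigma^d}\;\E^o\bigl[\eps(f,o)\,|\det\nabla^2f(o)|\,W\bigr]\,,
\end{equation}
where
$$W=\int w(Y_e)\,K(o,y(e))\dd e\,.$$
Write $W=W_{\rm near}+W_{\rm far}$, according as $\rho(o,y(e))<R$ or not.

\begin{lemma}\label{L: pointwise}
For all sufficiently small $\delta$, every $f\in V$ and every $y\in M$,
$$\int_{\rho(y(e),y)<R}\bigl(|w(Y_e)|+\delta|q(Y_e)|\bigr)\dd e\le C\Lambda_y^d\,.$$
\end{lemma}
\begin{proof}
The integrand is at most $C\delta^{-d}$. By \eqref{E: Hessian} and the choice of $b$, it vanishes unless $y(e)$ lies in the set
$$A=\{x:\ |\nabla f(x)|\le C\delta,\ \|(\nabla^2f(x))^{-1}\|\le C\}\,.$$
Cover $B(y,R)$ by $C\Lambda_y^d$ balls of radius $c/\Lambda_y$. Suppose $x,x'\in A$ lie in the same ball. If $c$ is small, Taylor's formula along the geodesic between them gives $\operatorname{dist}(x,x')\le C(|\nabla f(x)|+|\nabla f(x')|)\le C\delta$. Hence $A\cap B(y,R)$ has volume at most $C\Lambda_y^d\delta^d$. The same holds for $B(-y,R)$, since $A=-A$.
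\end{proof}

\begin{lemma}\label{L: T}
$\E T^2\le C|M|(\delta^{-1}+S)$.
\end{lemma}
\begin{proof}
Fix $e$, let $y=y(e)$, and integrate $\E\,q(Y_e)q(Y_{e'})$ over $e'$. By Lemma~\ref{L: pointwise}, \eqref{E: conditional moments} and \eqref{E: norms}, the frames with $\rho(y(e'),y)<R$ contribute at most
$$C\delta^{-1}\,\E\bigl[|q(Y_e)|\Lambda_y^d\bigr]\le C\delta^{-1}\,.$$
By Lemma~\ref{L: Gaussian} and \eqref{E: S}, the others contribute at most $C\|q\|_1^2S\le CS$.
\end{proof}

The next lemma controls the effect of the translations on distant walls.

\begin{lemma}\label{L: far}
$\E^oW_{\rm far}^2\le C(\delta S+\delta^2S^2)$.
\end{lemma}
\begin{proof}
Expand the square as an integral over frames $e,e'$ based at points $y,y'$ with $\rho(o,y)\ge R$ and $\rho(o,y')\ge R$. Let $X$ be the vector $X_{e_0}$ for a frame $e_0$ at $o$, so that $\P^o$ is conditioning on $X=0$.

First consider $\rho(y,y')<R$. The covariance matrix of $(X,Y_e)$ is at least $\frac34I$. So $Y_e$ has a bounded density under $\P^o$, and \eqref{E: conditional moments} and \eqref{E: norms} give $\E^o[|w(Y_e)|\Lambda_y^d]\le C\delta$. Use $2|K(o,y)K(o,y')|\le K(o,y)^2+K(o,y')^2$, symmetry in $e$ and $e'$, and Lemma~\ref{L: pointwise}. This part of the integral is then at most
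$$C\delta\int_MK(o,y)^2\dd y\le C\delta S\,.$$

For $\rho(y,y')\ge R$, put $\kappa_1=\kappa(o,y)$, $\kappa_2=\kappa(o,y')$ and $\kappa_3=\kappa(y,y')$. By Lemma~\ref{L: Gaussian} and \eqref{E: norms}, the remaining part is at most
$$C\delta^2\iint\kappa_1\kappa_2\bigl(\kappa_3^2+\kappa_1\kappa_2\kappa_3+\kappa_1^2\kappa_2^2\bigr)\dd y\dd y'\,.$$
The integrand is at most $\frac12(\kappa_1^2+\kappa_2^2)\kappa_3^2+2\kappa_1^2\kappa_2^2$. By \eqref{E: S}, its integral is at most $CS^2$.
\end{proof}

\begin{lemma}\label{L: near}
There exist $c_0,\delta_1>0$ such that for all $\delta\le\delta_1$ and all sufficiently large $n$, uniformly in $\delta$,
$$\E^o\bigl[\eps(f,o)\,|\det\nabla^2f(o)|\,W_{\rm near}\bigr]\ge c_0\,.$$
\end{lemma}
\begin{proof}
The balls $B(o,R)$ and $B(-o,R)$ contribute equally. Indeed, replacing $e$ by its antipodal image multiplies both $Y_e$ and $K(o,y(e))$ by $(-1)^n$. For odd $n$ we then also replace $f$ by $-f$ and use \eqref{E: eps}. So it is enough to consider
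$$Q=|\det\nabla^2f(o)|\int_{y(e)\in B(o,R)}w(Y_e)K(o,y(e))\dd e\,.$$
Let $\bar b$ be the average of $b(Z_e)$ over the frames at $o$. We claim that
\begin{equation}\label{E: Q}
\E^o|Q-\sigma^d\bar b|\to0\qquad\text{as }(n,\delta)\to(\infty,0)\,.
\end{equation}

Take any such sequence of $(n,\delta)$. By Skorokhod's theorem we may suppose that, in normal coordinates at $o$, the conditioned functions $f$ converge a.s.\ to $F^\circ$ in $C^m(B(0,R+1))$. Here $m\geq3$ exceeds the order of all derivatives used in $Y_e$. Almost surely the origin is a non-degenerate singular zero of $F^\circ$, and by Lemma~\ref{L: limit}(b) there is no other. Thus, eventually, $w(Y_e)$ vanishes unless $y(e)$ is within distance $O(\delta)$ of $o$, with a random implied constant. At $y=\exp_o(\delta u)$, with $u$ bounded,
$$f(y)/\delta\to0\,,\qquad\nabla f(y)/\delta-\nabla^2f(o)u\to0\,,\qquad K(o,y)\to1\,.$$
For an orthogonal matrix $O$ we have
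$$\int_{\R^d}\eta\bigl(\sigma^{-1}O\,\nabla^2f(o)u\bigr)\dd u=\sigma^d/|\det\nabla^2f(o)|\,.$$
Since $\chi(0)=1$ and $b$ is continuous, it follows that $Q-\sigma^d\bar b\to0$ a.s. By Lemma~\ref{L: pointwise}, $|Q|\le C\Lambda_o^{2d}$, which is bounded in $L^2(\P^o)$. This proves \eqref{E: Q}.

Finally, $|\eps|\le2$, and $\E^o[\eps\bar b]=\E^o[\eps\,b(Z_e)]$ by invariance under the stabilizer of $o$. Now apply Proposition~\ref{P: b}.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{E: both}]
Take $\delta=\delta_0/S$, where $\delta_0\le\min(\delta_1,1)$ is a small constant. By \eqref{E: eps}, the Cauchy--Schwarz inequality and Lemma~\ref{L: far},
$$\E^o\bigl|\eps(f,o)\det\nabla^2f(o)\,W_{\rm far}\bigr|\le C\sqrt{\delta_0}\,.$$
Fix $\delta_0$ so that this is at most $c_0/2$. Then \eqref{E: covariance} and Lemma~\ref{L: near} give $\Cov(N,T)\ge c|M|$, while Lemma~\ref{L: T} gives $\E T^2\le C|M|S$. Therefore
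$$\Var N\ge\frac{\Cov(N,T)^2}{\E T^2}\ge\frac{c|M|}{S}\,.\qedhere$$
\end{proof}

\section{Proof of the upper bound}\label{S: upper}

Let $P_tN(f)=\E'N(e^{-t}f+\tau f')$, where $\tau=\sqrt{1-e^{-2t}}$ and $\E'$ averages over an independent copy $f'$ of $f$. We use the standard identity for the Ornstein--Uhlenbeck semigroup,
\begin{equation}\label{E: OU}
\Var N=2\int_0^\infty\E\|\nabla P_tN\|^2\dd t\,,
\end{equation}
in which the gradient is taken in $V$. Write $X_x$ for $X_e$ with $e$ any frame at $x$; its length and its span do not depend on the choice.

\begin{lemma}\label{L: two points}
There is $r_1\in(0,1)$ such that if $r=\operatorname{dist}(x,x')\le r_1$, then the conditional covariance matrix of $\nabla f(x')$ given $X_x$ is at least $cr^2I$.
\end{lemma}
\begin{proof}
Let $x'=\exp_x(rv)$, and identify tangent spaces by parallel transport. For a unit vector $v'$,
$$\nabla f(x')\cdot v'=\nabla f(x)\cdot v'+r\,\nabla^2f(x)(v,v')+O(r^2)$$
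in $L^2(\P)$. By Lemmas~\ref{L: limit}(c) and~\ref{L: kernel}(b), and compactness, $\nabla^2f(x)(v,v')$ is at distance at least $c$ from the span of $X_x$.
\end{proof}

Using a maximal $r_1/2$-separated set, partition $M$ into at most $C|M|$ cells $B$ of diameter at most $r_1$, whose unit neighbourhoods have bounded overlap. Sobolev embedding and Lemma~\ref{L: kernel}(d) give
\begin{equation}\label{E: Bessel}
\sum_B\sup_Bh^2\le CS\|h\|^2\,,\qquad h\in V\,.
\end{equation}

Apply Proposition~\ref{P: fibres} with $\varphi$ the density of $e^{-t}f+\tau f'$ given $f$. The restriction of $\varphi$ to $V_x$ has total mass $(2\pi)^{-(d+1)/2}\psi(x)$, where
$$\psi(x)=\tau^{-d-1}\exp\bigl(-e^{-2t}|X_x|^2/(2\tau^2)\bigr)\,.$$
After normalization it is the law of the orthogonal projection of $e^{-t}f+\tau f'$ onto $V_x$. For $x\in B$, the mean of the absolute Hessian determinant at $x$ under this law is at most $C\Lambda_B^d$, where $\Lambda_B=1+\|f\|_{C^2(B)}$. Consequently
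$$|\partial_hP_tN|\le Ce^{-t}\sum_BI_B\sup_B|h|\,,\qquad I_B=\Lambda_B^d\int_B\psi(x)\dd x\,.$$
By the Cauchy--Schwarz inequality and \eqref{E: Bessel},
\begin{equation}\label{E: gradient}
\|\nabla P_tN\|^2\le Ce^{-2t}S\sum_BI_B^2\,.
\end{equation}

\begin{lemma}\label{L: cell}
$\E I_B^2\le C\tau^{-1}\log^{2d+1}(2/\tau)$.
\end{lemma}
\begin{proof}
For $t\ge1$ the function $\psi$ is bounded and the claim is clear, so let $t\le1$. Then $\E\psi(x)\le C$. For $x,x'\in B$ at distance $r$, discard the term $f(x')^2$ in the exponent of $\psi(x')$ and use Lemma~\ref{L: two points}:
$$\E(\psi(x')\mid X_x)\le C\tau^{-d-1}\min\bigl(1,(\tau/r)^d\bigr)\le C\tau^{-1}(\tau+r)^{-d}\,.$$
Hence $\E(\int_B\psi)^2\le C\tau^{-1}\log(2/\tau)$. This deals with the event $\Lambda_B\le\log(2/\tau)$. Its complement contributes at most
$$C\tau^{-2d-2}\,\E\bigl[\Lambda_B^{2d};\ \Lambda_B>\log(2/\tau)\bigr]\,,$$
which is bounded because $\Lambda_B$ has Gaussian tails.
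\end{proof}

Since $\tau$ is comparable to $\sqrt t$ for small $t$, the bound of Lemma~\ref{L: cell} is integrable against $e^{-2t}\dd t$. Now \eqref{E: OU} and \eqref{E: gradient} give $\Var N\le C|M|S$. This completes the proof of \eqref{E: both}, and so of Theorems~\ref{T: main} and~\ref{T: harmonics}.

\begin{rema}
Both theorems also hold for the number of components of the hypersurface $\{f=0\}$ in $\R P^d$. The points $\pm x$ are then identified, so $|\eps|\le1$, and the configuration of \S\ref{S: pinch} gives $\eps=1$. Only constants change in the proofs.
\end{rema}

\section*{Appendix 1: The covariance kernels}

We prove Lemma~\ref{L: kernel}. Write $K(x,y)=\mathsf k(\cos\theta)$, where $\cos\theta=x\cdot y/L^2$. Let $C_n^\nu$ be the Gegenbauer polynomials and put $\nu_0=(d-1)/2$. For (H), $\mathsf k$ is proportional to $C_n^{\nu_0}$. Summing the reproducing kernels of the $\mathcal H_\ell$ shows that for (B) it is proportional to $C_n^{\nu_0+1}-C_m^{\nu_0+1}$. Here $m$ is the largest non-negative integer below $\alpha n$ with the parity of $n$, and the second term is absent if $\alpha=0$.

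For fixed $\nu>0$ we use the following facts from \cite[\S4.7 and \S7.33]{Sz}: $C_n^\nu(1)$ has order $n^{2\nu-1}$; $(C_n^\nu)'=2\nu C_{n-1}^{\nu+1}$; and
$$|C_n^\nu(\cos\theta)|\le Cn^{2\nu-1}(1+n\theta)^{-\nu}\,,\qquad0\le\theta\le\pi/2\,.$$
They give
$$|\mathsf k^{(j)}(\cos\theta)|\le C_jL^{2j}(1+L\theta)^{-\beta-j}\,.$$
For (K), where $\mathsf k(t)=t^n$, this bound is elementary and holds with any exponent in place of $\beta$. Every derivative of positive order of $x\cdot y/L^2$ on $M\times M$ is $O((1+L\theta)/L^2)$. The chain rule gives (a) for $\theta\le\pi/2$, and parity gives the rest.

The covariance of $f_e$ converges locally uniformly to that of $F$. For (B) and (H) this is the Mehler--Heine formula \cite[\S8.1]{Sz}, and for (K) it is the limit $\cos^n(r/\sqrt n)\to e^{-r^2/2}$. The bounds in (a) give convergence of derivatives and tightness, which proves (b).

In all cases $\mathsf k$ is a convex combination of the polynomials $C_\ell^{\nu_0}/C_\ell^{\nu_0}(1)$, with positive weight on $\ell=n$. These have modulus at most $1$ on $[-1,1]$, with strict inequality on $(-1,1)$ when $\ell\ge1$. This proves (c).

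For (B) and (H) we have $\int_Mh^2=\|h\|^2|M|/\dim V\le CS\|h\|^2$. The eigenvalues of $-\Delta_M$ on $V$ are at most $d$, so elliptic estimates give (d). For (K), the kernels $\nabla_x^j\nabla_y^jK$ have uniformly bounded integrals in each variable, and (d) follows from Schur's test.

\section*{Appendix 2: Proof of Lemma~\ref{L: Gaussian}}

The characteristic function of $(X,Y,Y')$ at $\omega=(s,t,t')$ is
$$e^{-|\omega|^2/2}\,e^{-A_1-A_2-A_3}\,,$$
where $A_1,A_2,A_3$ are bilinear forms with $|A_1|\le\kappa_1|s||t|$, $|A_2|\le\kappa_2|s||t'|$ and $|A_3|\le\kappa_3|t||t'|$. In particular $|A_1|+|A_2|+|A_3|\le|\omega|^2/4$.

Obtain the joint density at $(0,y,y')$ by Fourier inversion, and expand the second exponential in monomials $A_1^iA_2^jA_3^l$. The preceding bound justifies integration term by term. A monomial has degree $i+l$ in $t$. As a function of $y$, its contribution is therefore the Gaussian density times a polynomial of degree at most $i+l$. Since $\phi$ is balanced, integration against $\phi(y)\phi(y')$ kills the term unless $i+l\ge2$ and, likewise, $j+l\ge2$.

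Each surviving monomial is divisible by $A_3^2$, by $A_1A_2A_3$, or by $A_1^2A_2^2$. So the surviving terms of the series have total modulus at most
$$\bigl(|A_3|^2+|A_1A_2A_3|+|A_1A_2|^2\bigr)e^{|\omega|^2/4}\,.$$
Integrating against $e^{-|\omega|^2/2}$ bounds their contribution to the density by $C(\kappa_3^2+\kappa_1\kappa_2\kappa_3+\kappa_1^2\kappa_2^2)$, uniformly in $y,y'$. It remains to integrate against $|\phi(y)\phi(y')|$ and divide by the density of $X$ at $0$.\qed

\section*{Appendix 3: Beyond square-integrable kernels}

For (H), the predicted order $n^d$ is the geometric mean of our two bounds, and we do not know how to reach it. The essential loss in \S\ref{S: lower} occurs when the product $\eps(f,o)W_{\rm far}$ is replaced by its modulus. The variable $W_{\rm far}$ collects small contributions from nearly singular zeros all over the sphere. We allow for the possibility that the sign of the jump at $o$ always opposes it, and this forces $\delta\le c/n$.

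On $S^2$, that sign is determined as soon as one branch of the nodal line leaving the singular zero has closed up. A bound on the probability that all four branches travel far would therefore limit the dependence. We have no such bound for spherical harmonics, and the order of $\Var N$ in case (H) remains open.

\end{document}
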